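\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[]{Soliton models for singularities of the Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\heat}{(\partial_t-\Delta)}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that every singularity of a rational, zero Maslov Lagrangian mean curvature flow has a smooth, non-flat blow-up limit which is either special Lagrangian or a translating soliton. This holds in all dimensions, with no assumption on the density, the multiplicity or the singular set of the tangent flow.
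\end{abstract}

\maketitle

\section{Introduction}

Suppose that a mean curvature flow becomes singular at a point $x_0$ and a time $T$. Rescaling around well chosen points of large curvature near $(x_0,T)$ produces smooth, non-flat ancient solutions, called blow-up limits. A basic question is whether a soliton can be found among them. At a type I singularity Huisken's monotonicity formula \cite{Hui} provides a self-shrinker. At a type II singularity one expects a steady soliton, that is, a minimal submanifold or a translator. This was confirmed for curves by Altschuler \cite{Alt}, and for mean convex hypersurfaces by Huisken-Sinestrari \cite{HS} using Hamilton's Harnack inequality \cite{Ham}. Neither argument is available when the dimension and codimension both exceed one. In this paper we answer the question for the flows which arise in the search for special Lagrangians.

Let $(X,\omega,\Omega)$ be either $\bC^n$ or a compact, Ricci-flat Calabi-Yau manifold of complex dimension $n$. An immersed Lagrangian $L$ is {\em zero Maslov} if $\Omega|_L=e^{\sqrt{-1}\theta}d{\rm Vol}_L$ for a real valued function $\theta$, the Lagrangian angle. Its mean curvature is then $H=J\nabla\theta$, and $L$ is {\em special Lagrangian} if $\theta$ is constant. We call $L$ {\em rational} if the symplectic areas of discs in $X$ bounded by loops in $L$ lie in a discrete subgroup of $\bR$. These conditions are preserved by the mean curvature flow \cite{Smo, Nev1}, and Thomas-Yau \cite{TY} proposed using the flow to construct special Lagrangians. Neves showed that singularities cannot be avoided \cite{Nev2}, and that every tangent flow is a union of special Lagrangian cones, possibly with multiplicities and with different angles \cite{Nev1}. In particular the singularities are of type II. In Joyce's program \cite[Section 3]{Joy} the expected models are special Lagrangians and Lagrangian translators, such as those of Joyce-Lee-Tsui \cite{JLT}.

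If the tangent flow has a single angle, then every blow-up limit is special Lagrangian (cf.\ \cite{LLS}). When the cone also has multiplicity one and a smooth, integrable link, much finer information is known by work of Lotay-Schulze-Sz\'ekelyhidi \cite{LSS2} and Li-Sz\'ekelyhidi \cite{LS}; see also \cite{Law, StS}. The difficulty lies in the case of several angles. Apart from equivariant flows \cite{SS, Wood}, the strongest result we know of is due to Lotay-Schulze-Sz\'ekelyhidi \cite{LSS1}. They prove that an exact, almost calibrated ancient flow is a translator if a blow-down consists of two planes with distinct angles meeting along a line. Translators of this kind are the subject of the recent classification \cite{Tr}. Together with \cite{LLS}, the theorem of \cite{LSS1} shows that the type II blow-ups of a rational, almost calibrated flow are solitons when $n=2$ and the density is less than $3$.

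Our first theorem produces a soliton in every dimension and at every density. We call $(x_0,T)$ a singular point if the second fundamental form $A$ is unbounded along a sequence of points of the flow converging to $(x_0,T)$.

\begin{thm}\label{thm: main1}
Let $L_t\subset X$, $0\leq t<T\leq\infty$, be a mean curvature flow of closed, immersed, rational, zero Maslov Lagrangians, and let $(x_0,T)$ be a singular point. Then there are points $(q_i,t_i)\rightarrow(x_0,T)$ on the flow and scales $s_i\rightarrow0$ such that the rescaled flows
\[
s_i^{-1}\big(L_{t_i+s_i^2t}-q_i\big),\qquad t\leq 0,
\]
converge smoothly, in the pointed sense, to a complete, non-flat, exact Lagrangian flow in $\bC^n$ of bounded curvature which is either a special Lagrangian or a translator.
\end{thm}

In fact a soliton appears near every point of large curvature.

\begin{cor}\label{cor: main}
Let $L_t$ be as in Theorem~\ref{thm: main1}. For each $\delta>0$ there is a constant $K$ with the following property. If $|A|=a\geq K$ at some point of the flow, then within parabolic distance $K/a$ of this point, and at a scale at most $K/a$, the flow is $\delta$-close to a special Lagrangian or a translator having $|A|=1$ at its base point.
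\end{cor}

Both statements come from a theorem about ancient solutions. A {\em limit flow} is a smooth pointed limit of parabolic rescalings with arbitrary centers and scales; see Definition~\ref{defn: limit}, where $\delta$-closeness is also defined.

\begin{thm}\label{thm: main2}
Let $L_t\subset\bC^n$, $t\leq0$, be a non-flat, properly immersed, exact Lagrangian mean curvature flow with uniformly bounded Lagrangian angle and area ratios. Then it has a non-flat limit flow which is either
\begin{itemize}
\item[$(i)$] a special Lagrangian, or
\item[$(ii)$] a translator with $H=v^{\perp}\not\equiv0$, each of whose blow-down sequences subconverges smoothly for $t<0$ to a finite union of planes containing $v$.
\end{itemize}
\end{thm}

\begin{rk}
The passage to a limit flow in Theorem~\ref{thm: main2} is necessary. The product of $\bR^{n-1}$ with one of the ancient trombone curves of Angenent-You \cite{AY} satisfies the hypotheses and is not a soliton. Correspondingly, Theorem~\ref{thm: main1} does not assert that every blow-up limit is a soliton, or that $s_i^{-1}$ is comparable to the maximum of the curvature.
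\end{rk}

The method is adapted from the work of Collins-Li \cite{CL} on cylindrical tangent cones to exact special Lagrangians. Their idea is that the primitive $\beta$ of the Liouville form, and the coordinates conjugate to the axis of the cylinder, are harmonic functions on the whole Lagrangian. The mean value inequality therefore carries estimates for these functions into the region where the Lagrangian is not a graph. Such estimates enlarge the graphical region, and linear analysis there improves the estimates in turn. We run the same loop on an ancient flow, with $\beta$ replaced by the function
\[
w=\beta+2t\theta
\]
of Neves \cite{Nev1}, which solves the heat equation. From \cite{JLT, LSS1} we take the fact that a flow is a steady soliton exactly when $\theta$ is the restriction of an affine function.

Here is a sketch of the argument. Think of an ancient flow at a very negative time as a collection of nearly flat sheets, joined far from the origin at small, highly curved tips. For curves this picture is established in \cite{CSSZ}. Near a tip of size $s$, at position $q$ and time $t$, one has
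\begin{equation}\label{eq: introTip}
w=2t\theta+\omega(q,\bx)+{\rm const}+O(s^2),
\end{equation}
where $\bx$ is the position vector. So the tip is close to a soliton, or to a product with a line, as soon as $w$ is sufficiently close there to a suitable affine function. Suppose that this never happens. Then $w$ cannot be small near a tip, and we get $|t|+s|q|\leq C\sup|w|$. Thus a bound for $w$ pushes the tips far away. Distant tips force the sheets to be extremely flat, so that $w$ is almost affine on each sheet, and the mean value inequality turns this into a better bound for $w$ everywhere. After iterating, the sheets converge rapidly to affine planes. We can then compute $w$ at the tips, and we find that it is close to $-\omega(q,\bx)$. By \eqref{eq: introTip} the tips translate with velocity $q/t$ after all.

Two points need care before this loop can start.
\begin{itemize}
\item[(i)] No growth bound for $\beta$ is given, since intrinsic distances may be much larger than extrinsic ones. We show in Proposition~\ref{prop: subquad} that $w=o(|\bx|^2+|t|)$ on any ancient flow in our class.
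\item[(ii)] A blow-down may be a very singular cone with multiplicity, in which case there are no sheets. Using (i) we show in Proposition~\ref{prop: planes} that this can only happen if some limit flow is already a non-flat special Lagrangian.
\end{itemize}

Section~\ref{sec: basic} contains the facts we need about the heat equation and about limit flows. Section~\ref{sec: sheets} deals with (i) and (ii), and estimates the size of the sheets in terms of $w$. In Section~\ref{sec: decay} we prove the decay estimates, and conclude with the proofs of the results stated above.

\subsection{Notation}
The following conventions are used in the rest of the paper.
\begin{itemize}
\item A flow is a family of immersions $F(\cdot,t)$ of a manifold $L$ with $\partial_tF=H$, and $L_t$ is the immersed submanifold at time $t$. A point of the flow is a pair $Z=(p,t)$ with $p\in L$. Areas and integrals are counted with multiplicity. Properness is understood on compact time intervals.
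\item On $\bC^n$ we have $\omega(a,b)=\langle Ja,b\rangle$. The Liouville form is $\lambda=\langle J\bx,\cdot\rangle$, and a Lagrangian is exact if $\lambda$ pulls back to an exact form.
\item A function $u$ on a flow is {\em caloric} if $\heat u=0$. The angle $\theta$ and all affine functions of $\bx$ are caloric.
\item We write $\rho_{q,\tau}=(4\pi(\tau-t))^{-n/2}\exp\big(-\frac{|\bx-q|^2}{4(\tau-t)}\big)$ and $\rho=\rho_{0,0}$. If $Z=(p,\tau)$ then $\rho_Z=\rho_{F(Z),\tau}$.
\item $Q_R$ is the set of points of the flow with $|\bx|\leq R$ and $-R^2\leq t\leq0$. If $Z=(p,\tau)$, then $U(Z,r)$ is the connected component containing $Z$ of the set of points with ${\rm dist}(F,F(Z))<r$ and $\tau-r^2<t\leq\tau$.
\item $\psi:\bR\rightarrow[0,1]$ is a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $y\psi'(y)\leq0$.
\item Constants $C$ may change from one line to the next. They may depend on the flow, and on any sequence under consideration, but not on the index of the sequence.
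\end{itemize}

\section{Basic Results}\label{sec: basic}

\subsection{Caloric functions on exact flows}

\begin{defn}\label{defn: adm}
An {\bf admissible flow} is a mean curvature flow $F:L\times(-\infty,0]\rightarrow\bC^n$ of complete, connected, exact, zero Maslov Lagrangians for which $|A|$, $|\theta|$ and the area ratios $r^{-n}\mathcal H^n(L_t\cap B_r(q))$ are uniformly bounded.
\end{defn}

The curvature and area bounds imply that an admissible flow is properly immersed. We fix an admissible flow for the rest of this subsection. The next computation is due to Neves \cite{Nev1}.

\begin{lem}\label{lem: w}
There is a caloric function $w\not\equiv0$ such that, for all $q\in\bC^n$ and $\tau\in\bR$, the caloric function $w_{q,\tau}:=w-2\tau\theta-\omega(q,\bx)$ satisfies
\begin{equation}\label{eq: gradw}
\nabla w_{q,\tau}=J\big((\bx-q)^{\perp}-2(t-\tau)H\big)
\end{equation}
and
\begin{equation}\label{eq: hessw}
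|\nabla^2w_{q,\tau}|+|\partial_tw_{q,\tau}|\leq C(n)\big(|\bx-q||A|+|t-\tau||\nabla A|\big).
\end{equation}
\end{lem}
\begin{proof}
Choose $\beta$ with $d\beta=F^*\lambda$. Since $L_t$ is Lagrangian, $\nabla\beta=J\bx^{\perp}$ and $\nabla^2\beta=\langle J\bx,A\rangle$. By Cartan's formula
\[
\partial_tF^*\lambda=2\omega(H,\cdot)+d\langle J\bx,H\rangle=d(\Delta\beta-2\theta).
\]
As $L$ is connected, we may add a function of $t$ to $\beta$ so that $\heat\beta=-2\theta$. Then $w=\beta+2t\theta$ is caloric, and after adding a constant it is not identically zero. The formulas follow from $\nabla\theta=-JH$ and $\partial_tw_{q,\tau}=\Delta w_{q,\tau}$.
\end{proof}

We recall the weighted monotonicity formula \cite{Hui}; for the non-compact setting see \cite[Chapter 4]{Eck} or the appendix of \cite{LSS1}. Suppose that $h\geq0$ and $g$ have polynomial growth in $\bx$, locally uniformly in $t$, and that $\heat h\leq g$. Then for $t_1<t_2<\tau\leq 0$,
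\begin{equation}\label{eq: mono}
\int_{L_{t_2}}h\rho_{q,\tau}\leq\int_{L_{t_1}}h\rho_{q,\tau}+\int_{t_1}^{t_2}\!\!\int_{L_t}g\rho_{q,\tau}.
\end{equation}
If the kernel is centered at a point $Z$ of the flow, then the limit of the left hand side as $t_2\rightarrow\tau$ is at least $h(Z)$. In particular a caloric function $u$ of polynomial growth satisfies the mean value inequality
\begin{equation}\label{eq: mv}
u(Z)^2\leq\int_{L_t}u^2\rho_Z\qquad\text{for }Z=(p,\tau)\text{ and }t<\tau.
\end{equation}
Applying this to affine functions shows that a flow which is flat at one time stays flat.

Let $\Theta=\lim_{t\rightarrow-\infty}\int_{L_t}\rho$, which is finite. By \eqref{eq: gradw}, Huisken's formula reads
\begin{equation}\label{eq: huisken}
\Theta-\int_{L_{t_0}}\rho=\int_{-\infty}^{t_0}\!\int_{L_t}\frac{|\nabla w|^2}{4t^2}\,\rho.
\end{equation}
Taking $h=\theta^2$ and $g=-2|H|^2$ in \eqref{eq: mono} gives the scale invariant bound
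\begin{equation}\label{eq: energy}
\int_{-\infty}^{\tau}\!\int_{L_t}|H|^2\rho_{q,\tau}\leq C,
\end{equation}
with $C$ independent of $(q,\tau)$.

The following substitute for \eqref{eq: mv} does not require a growth bound on the function itself.

\begin{lem}\label{lem: mass}
There is an absolute constant $C_0$ with the following property. Let $u$ be a caloric function whose gradient has polynomial growth, let $Z=(p,\tau)$ and $t_1<\tau$, and let $E>0$ satisfy
\[
\int_{t_1}^{\tau}\!\int_{L_t}|\nabla u|^2\rho_Z\leq E^2.
\]
Then the subset of $L_{t_1}$ where $|u-u(Z)|\leq C_0E$ has $\rho_Z$-measure at least $\frac12$.
\end{lem}
\begin{proof}
For $M>0$ the bounded function $h=\psi((u-u(Z))/M)$ satisfies $\heat h\leq M^{-2}\sup|\psi''|\,|\nabla u|^2$. By \eqref{eq: mono},
\[
1\leq\int_{L_{t_1}}h\rho_Z+M^{-2}E^2\sup|\psi''|.
\]
Choose $M$ so that the last term equals $\frac12$.
\end{proof}

\subsection{Limit flows}

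In this subsection $F$ is a flow as in Theorem~\ref{thm: main1} or Theorem~\ref{thm: main2}. Given points $Z_i=(p_i,t_i)$ and scales $s_i>0$, put $q_i=F(Z_i)$ and
\[
F_i(p,t)=s_i^{-1}\big(F(p,t_i+s_i^2t)-q_i\big).
\]
In the setting of Theorem~\ref{thm: main1} we require $s_i\rightarrow0$, and we read this formula in the normal coordinates at $q_i$ given by a special unitary frame.

\begin{defn}\label{defn: limit}
An admissible flow $F_\infty$ on a pointed manifold $(L^\infty,p_\infty)$ is a {\bf limit flow} of $F$ if, for some sequence $(Z_i,s_i)$, there are embeddings $\phi_i$ of an exhaustion of $L^\infty$ into $L$, with $\phi_i(p_\infty)=p_i$, such that $F_i(\phi_i(\cdot),\cdot)\rightarrow F_\infty$ smoothly on compact subsets of $L^\infty\times(-\infty,0]$.

If $F_\infty$ is not flat we call $(Z_i,s_i)$ a {\bf tip sequence}. An estimate holds {\bf near the tips} if, for each compact subset of $L^\infty\times(-\infty,0]$, it holds uniformly at the corresponding points $(\phi_i(p),t_i+s_i^2t)$ as $i\rightarrow\infty$.
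\end{defn}

We say that $F$ is $\delta$-close to $F_\infty$ at $Z_i$ and at scale $s_i$ if the two maps above differ by less than $\delta$ in $C^{\lfloor1/\delta\rfloor}$, on the product of the intrinsic ball of radius $1/\delta$ about $p_\infty$ with $[-1/\delta,0]$. By a diagonal argument, a limit flow of a limit flow of $F$ is a limit flow of $F$.

Tip sequences are found by the usual point selection.

\begin{lem}\label{lem: pick}
Let $Y_i$ be points of the flow and $r_i>0$ radii with $r_i|A|(Y_i)\rightarrow\infty$. In the setting of Theorem~\ref{thm: main1} assume also that $r_i\rightarrow0$. After passing to a subsequence, there is a tip sequence $(Z_i,s_i)$ with $s_i\leq|A|(Y_i)^{-1}$ such that the points near the tips lie in $U(Y_i,r_i)$.
\end{lem}
\begin{proof}
Let $K_i=\frac14r_i|A|(Y_i)$, and start from $Z=Y_i$. Whenever $U(Z,K_i/|A|(Z))$ contains a point with $|A|>2|A|(Z)$, replace $Z$ by such a point. The successive radii sum to at most $r_i/2$, so all these sets lie in the relatively compact set $U(Y_i,r_i)$. The process therefore stops at some $Z_i$, and we put $s_i=|A|(Z_i)^{-1}$.

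The flow $F_i$ has $|A|=1$ at $(p_i,0)$ and $|A|\leq2$ on $U((p_i,0),K_i)$. Its speed is bounded there, so this set contains any fixed intrinsic parabolic neighborhood of $(p_i,0)$ for large $i$. By the interior estimates and compactness for mean curvature flow \cite{Eck, CH}, a subsequence converges to a complete, connected, non-flat ancient Lagrangian flow with $|A|\leq2$.

It remains to check that the limit is admissible. In the setting of Theorem~\ref{thm: main2}, exactness and the bounds pass to the limit directly. In the setting of Theorem~\ref{thm: main1}, $\theta$ is bounded by the maximum principle. The total area decreases, so the monotonicity formula on time intervals of length at most one bounds the area ratios at scales $r\leq1$ (see \cite[Section 4]{White} for curved $X$). Finally, $\omega(H,\cdot)=-d\theta$ is exact, so the symplectic areas of discs with boundary on $L_t$ lie in a discrete group independent of $t$. If $\gamma$ is a loop in a time slice of the limit, then $\phi_i(\gamma)$ bounds a disc of symplectic area $s_i^2(\frac12\int_\gamma\lambda+o(1))$. This tends to zero, so it vanishes for large $i$. Hence $\int_\gamma\lambda=0$.
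\end{proof}

The next lemma is how we recognize solitons; compare \cite[Proposition 2.5]{JLT}.

\begin{lem}\label{lem: criterion}
Let $(Z_i,s_i)$ be a tip sequence of an admissible flow.
\begin{itemize}
\item[$(i)$] There are constants $k_i$ such that, near the tips,
\[
w=2t_i\theta+\omega(q_i,\bx)+k_i+O(s_i^2).
\]
\item[$(ii)$] Let $c_i,k_i\in\bR$ and $v_i\in\bC^n$, with $m_i:=|c_i|+s_i|v_i|>0$. Suppose that $c_i\theta+\omega(v_i,\bx)+k_i=o(m_i)$ near the tips. Then the limit flow satisfies
\begin{equation}\label{eq: relation}
cH=v^{\perp}\quad\text{for some constant }(c,v)\in(\bR\times\bC^n)\setminus\{0\}.
\end{equation}
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{eq: gradw} and \eqref{eq: hessw}, near the tips we have $|\nabla w_{q_i,t_i}|=O(s_i)$ and $|\partial_tw_{q_i,t_i}|=O(1)$. Since $L^\infty$ is connected this gives $(i)$.

For $(ii)$, pass to a subsequence so that $m_i^{-1}(c_i,s_iv_i)\rightarrow(c,v)\neq0$. Dividing by $m_i$ and rescaling, we see that $c\theta+\omega(v,\bx)$ is constant on the limit flow. Its gradient is $J(v^{\perp}-cH)$.
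\end{proof}

If \eqref{eq: relation} holds with $c\neq0$, then the flow is a special Lagrangian or a translator. If it holds with $c=0$, then the flow splits off a line. Theorem~\ref{thm: main2} will follow once we know that the following class is empty.

\begin{defn}\label{defn: unsteady}
A non-flat admissible flow is {\bf unsteady} if none of its non-flat limit flows satisfies \eqref{eq: relation}.
\end{defn}

\section{Existence of Smooth Sheets}\label{sec: sheets}

Fix an admissible flow, and measure the size of $w$ by
\[
W(R)=\sup_{Q_R}|w|,\qquad \epsilon(R)=\sup_{R'\geq R}\frac{W(R')}{(R')^2}.
\]
The function $\epsilon$ is positive and non-increasing. The supremum defining $W$ includes the points of large curvature.

\begin{prop}\label{prop: subquad}
For every admissible flow, $\epsilon(R)\rightarrow0$ as $R\rightarrow\infty$.
\end{prop}
\begin{proof}
We first show that for every $\eta>0$,
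\begin{equation}\label{eq: inMeasure}
\lim_{t\rightarrow-\infty}\int_{L_t\cap\{|w|\geq4\eta|t|\}}\rho=0.
\end{equation}
For $M>0$ put $y=w/(\eta|t|+M)$ and $h=\psi(y)$. Since $y\psi'(y)\leq0$,
\[
\heat h=\frac{\eta\, y\psi'(y)}{\eta|t|+M}-\frac{\psi''(y)|\nabla w|^2}{(\eta|t|+M)^2}\leq\frac{C|\nabla w|^2}{\eta^2t^2}.
\]
So \eqref{eq: mono} and \eqref{eq: huisken} give, for $t<t_0<0$,
\[
\int_{L_t}(1-h)\rho\leq\Theta-\int_{L_{t_0}}h\rho+C\eta^{-2}\Big(\Theta-\int_{L_{t_0}}\rho\Big).
\]
The right hand side can be made arbitrarily small by choosing first $t_0$ very negative and then $M$ very large. Once $\eta|t|\geq M$, the function $h$ vanishes on $\{|w|\geq4\eta|t|\}$. This proves \eqref{eq: inMeasure}.

Now let $Z=(p,\tau)\in Q_R$. At time $-2R^2$ the kernels $\rho_Z$ and $\rho$ are comparable on $B_{KR}$, for each fixed $K$. By the area bounds, the mass of $\rho_Z$ outside this ball is small for large $K$. Hence \eqref{eq: inMeasure} implies that
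\begin{equation}\label{eq: inMeasure2}
R^{-2}w\rightarrow0\quad\text{in $\rho_Z$-measure on }L_{-2R^2},\text{ uniformly in }Z\in Q_R.
\end{equation}
From $|\nabla w|\leq|\bx|+2|t||H|$ and \eqref{eq: energy} we have
\[
\int_{-2R^2}^{\tau}\int_{L_t}|\nabla w|^2\rho_Z\leq CR^4.
\]
By Lemma~\ref{lem: mass}, $|w-w(Z)|\leq CR^2$ on a subset of $L_{-2R^2}$ of $\rho_Z$-measure at least $\frac12$. For large $R$ this subset contains a point with $|w|\leq R^2$, by \eqref{eq: inMeasure2}. Thus $W(R)\leq CR^2$ for large $R$, and so
\[
|w|\leq C(1+|\bx|^2+|t|).
\]
We may now apply the mean value inequality \eqref{eq: mv} to $w$. Together with this growth bound and \eqref{eq: inMeasure2}, it yields
\[
W(R)^2\leq\sup_{Z\in Q_R}\int_{L_{-2R^2}}w^2\rho_Z=o(R^4).\qedhere
\]
\end{proof}

A {\em blow-down sequence} is a sequence $L^i_t=R_i^{-1}L_{R_i^2t}$ with $R_i\rightarrow\infty$. On $L^i$ the role of $w$ is played by $w^i=R_i^{-2}w$, which tends to zero locally uniformly by Proposition~\ref{prop: subquad}. The integrals in \eqref{eq: huisken} and \eqref{eq: energy} converge and are scale invariant, so
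\begin{equation}\label{eq: blowdown}
\int_a^b\!\int_{L^i_t}\big(|H|^2+|\bx^{\perp}|^2\big)\rho\rightarrow0\qquad\text{for all }a<b<0.
\end{equation}

The next lemma is a pointwise form of Neves's observation \cite{Nev1} that a connected piece of an exact flow has a single angle in the limit. As in \cite{Nev1}, the idea is to compare the functions $w_{0,\tau}$ for two values of $\tau$; see \cite{CQZ} for related recent work.

\begin{lem}\label{lem: separation}
Let $L^i$ be a blow-down sequence and $K>1$. Let $U_i$ be connected sets of points of $L^i$ on which $|\bx|\leq K$ and $-K\leq t\leq-K^{-1}$. Then the oscillation of $\theta$ on $U_i$ tends to zero.
\end{lem}
\begin{proof}
Fix $\eta>0$, and let $r\in(0,1)$. In this proof $C$ may depend on $K$, but not on $\eta$ or $r$, and all estimates are uniform in $Z=(p,\tau)\in U_i$.

By \eqref{eq: gradw} the caloric function $u=w^i-2\tau\theta$ satisfies $|\nabla u|\leq|\bx|+2r^2|H|$ for $\tau-r^2\leq t\leq\tau$. So \eqref{eq: energy} gives
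\[
\int_{\tau-r^2}^{\tau}\int_{L^i_t}|\nabla u|^2\rho_Z\leq Cr^2.
\]
By Lemma~\ref{lem: mass} and the area bounds, $|u-u(Z)|\leq Cr$ on a subset of $L^i_{\tau-r^2}\cap B_C$ of $\rho_Z$-measure at least $\frac25$. Since $w^i\rightarrow0$ locally uniformly and $|\tau|\geq K^{-1}$, on this subset we have $|\theta-\theta(Z)|\leq Cr+o(1)$. Fix $r$ so small that this is at most $\eta$ for large $i$.

Apply \eqref{eq: mono} on $[-K-2,\tau-r^2]$, with the kernel $\rho_Z$ and with
\[
h=\psi\big((\theta-\theta(Z))/\eta\big),\qquad g=C\eta^{-2}|H|^2.
\]
On this interval $\rho_Z\leq Cr^{-n}\rho$, so the contribution of $g$ tends to zero by \eqref{eq: blowdown}. For large $i$, the set $\{|\theta-\theta(Z)|\leq2\eta\}\subset L^i_{-K-2}$ therefore has $\rho_Z$-measure at least $\frac13$. It follows that this set has area at least $C^{-1}$ in a ball $B_C$.

The total area of $L^i_{-K-2}\cap B_C$ is bounded. Hence $\theta(U_i)$ contains at most $C$ values which are pairwise more than $4\eta$ apart. As $\theta(U_i)$ is an interval, its length is at most $C\eta$ for large $i$.
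\end{proof}

\begin{prop}\label{prop: planes}
Suppose that an admissible flow has no non-flat special Lagrangian limit flow. Then $\Theta$ is an integer $N$. Every blow-down sequence has a subsequence converging smoothly, as immersions, on compact subsets of $\bC^n\times(-\infty,0)$, to a static union of $N$ Lagrangian planes through the origin. The planes need not be distinct.
\end{prop}
\begin{proof}
Suppose that the curvatures of the $L^i$ are unbounded on some compact subset of $\bC^n\times(-\infty,0)$. Apply Lemma~\ref{lem: pick} to the corresponding points $Y_i$ of the original flow, with $r_i=R_i$. By Lemma~\ref{lem: separation} the oscillation of $\theta$ on $U(Y_i,R_i)$ tends to zero. So the resulting non-flat limit flow is special Lagrangian, contrary to assumption.

The curvatures and all their derivatives are therefore locally bounded. By \eqref{eq: blowdown}, $H$ and $\bx^{\perp}$ tend to zero locally smoothly. The area bounds allow us to extract a smooth limit of $L^i_{-1}$ which is a proper immersion of a possibly disconnected manifold \cite{Br}. Since $H\rightarrow0$, the limit is the same at every negative time. It satisfies $\bx^{\perp}=0$, so each component is a smoothly immersed cone, that is, a plane through the origin. The Gaussian areas converge, so the number of components is $\Theta$.
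\end{proof}

Proposition~\ref{prop: planes} applies to any unsteady flow. For such a flow we now show that $w$ controls the position and the size of the tips.

\begin{prop}\label{prop: tips}
Let $(Z_i,s_i)$ be a tip sequence of an unsteady flow, and suppose that $R_i:=|q_i|+|t_i|^{1/2}\rightarrow\infty$. Then for large $i$
\[
|t_i|+s_i|q_i|\leq C\,W(2R_i).
\]
\end{prop}
\begin{proof}
Suppose that $R_i/s_i$ is bounded along a subsequence. Then $s_i\rightarrow\infty$, and the rescaled flows $F_i$ differ from the blow-down sequence with scales $s_i$ by bounded translations of space and time. Since $t_i\leq0$, Proposition~\ref{prop: planes} shows that the limit flow is flat, which is false. Hence $s_i=o(R_i)$.

It follows that the points near the tips lie in $Q_{2R_i}$. Moreover
\[
s_i^2=o\big(s_i|q_i|+s_i|t_i|^{1/2}\big)=o\big(s_i|q_i|+|t_i|+s_i^2\big),
\]
so that $s_i^2=o(m_i)$ for $m_i=2|t_i|+s_i|q_i|$. By Lemma~\ref{lem: criterion}$(i)$, near the tips
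\[
|2t_i\theta+\omega(q_i,\bx)+k_i|\leq W(2R_i)+o(m_i).
\]
If $W(2R_i)=o(m_i)$ along a subsequence, then by Lemma~\ref{lem: criterion}$(ii)$ the limit flow satisfies \eqref{eq: relation}. This is excluded by Definition~\ref{defn: unsteady}.
\end{proof}

As a result the sheets extend to a radius determined by $w$. This is our counterpart of the propagation of smallness in \cite[Section 3]{CL}. Put
\[
\Lambda(r)=\epsilon(r)^{-1/4},
\]
which is non-decreasing and tends to infinity.

\begin{cor}\label{cor: radius}
For an unsteady flow,
\[
\lim_{r\rightarrow\infty}\ \sup\big\{r|A|:\ t=-r^2,\ |\bx|\leq\Lambda(r)r\big\}=0.
\]
\end{cor}
\begin{proof}
Otherwise there are $r_i\rightarrow\infty$ and points $Y_i$ at time $-r_i^2$, with $|F(Y_i)|\leq D_i:=\Lambda(r_i)r_i$, for which $r_i|A|(Y_i)$ is bounded away from zero. Then $D_i|A|(Y_i)\rightarrow\infty$. Lemma~\ref{lem: pick}, with radii $D_i$, gives a tip sequence with $|q_i|\leq2D_i$ and $r_i^2\leq|t_i|\leq2D_i^2$. By Proposition~\ref{prop: tips},
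\[
r_i^2\leq CW(8D_i)\leq C\epsilon(r_i)D_i^2=C\epsilon(r_i)^{1/2}r_i^2.
\]
This contradicts Proposition~\ref{prop: subquad}.
\end{proof}

\section{Decay Estimates}\label{sec: decay}

Until the end of Proposition~\ref{prop: none} we work with a fixed unsteady flow. The first estimate says that wide sheets are very flat.

\begin{lem}\label{lem: curvature}
There is a constant $C$ such that, for all large $r$,
\[
|t|^{1/2}|A|+|t||\nabla A|\leq C\exp\big(-\Lambda(r)^2/C\big)
\]
on the region $\{t\leq-r^2,\ |\bx|\leq\frac14\Lambda(r)|t|^{1/2}\}$.
\end{lem}
\begin{proof}
Write $\Lambda=\Lambda(r)$ and $\mathcal P=\{t\leq-r^2,\ |\bx|\leq\Lambda|t|^{1/2}\}$. In any codimension $\heat|A|^2\leq c_n|A|^4$, where we may take $c_n\geq1$. By Corollary~\ref{cor: radius} and the monotonicity of $\Lambda(\cdot)$, for large $r$ we have $c_n|t||A|^2\leq\frac12$ on $\mathcal P$. Thus $h=|t|^{1/2}|A|^2$ satisfies
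\[
\heat h\leq0,\qquad h\leq|t|^{-1/2}\qquad\text{on }\mathcal P.
\]
Consider the barrier
\[
b=|t|^{-1/2}\exp\Big(\frac{|\bx|^2}{4n|t|}-\frac{\Lambda^2}{4n}\Big).
\]
Using $\heat|\bx|^2=-2n$ we compute
\[
\heat b=\Big(\frac{|\bx|^2}{4nt^2}-\frac{|\bx^{T}|^2}{4n^2t^2}\Big)b\geq0.
\]
On the lateral boundary of $\mathcal P$ we have $h\leq b$, and at time $-S$ we have $h\leq S^{-1/2}$. The maximum principle on the compact set $\mathcal P\cap\{t\geq-S\}$ gives $h\leq b+S^{-1/2}$. Letting $S\rightarrow\infty$ we obtain
\[
|t||A|^2\leq\exp\Big(-\frac{3\Lambda^2}{16n}\Big)\qquad\text{for }t\leq-r^2,\ |\bx|\leq\tfrac12\Lambda|t|^{1/2}.
\]
The bound for $\nabla A$ follows from the interior estimates on backward parabolic balls of radius $|t|^{1/2}$.
\end{proof}

The main decay estimate feeds this back into $w$. Lemma~\ref{lem: curvature} concerns only the sheets, and the mean value inequality transfers the improvement to the rest of the flow.

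\begin{prop}\label{prop: decay}
We have $W(R)\leq CR^{3/2}$ for all $R\geq1$.
\end{prop}
\begin{proof}
We claim that there is $C_1=C_1(n,N)$ such that, for each $K\geq1$,
\begin{equation}\label{eq: claim}
\limsup_{R\rightarrow\infty}\frac{W(KR)}{\epsilon(R)R^2}\leq C_1K.
\end{equation}
Take $R_i\rightarrow\infty$ realizing the limit superior. We may assume that the corresponding blow-down sequence converges to planes $\Pi_1,\ldots,\Pi_N$ as in Proposition~\ref{prop: planes}. By the definition of $\epsilon$, the caloric functions $u_i=w^i/\epsilon(R_i)$ satisfy
\begin{equation}\label{eq: dom}
|u_i|\leq\max\{1,|\bx|^2,|t|\}.
\end{equation}
By \eqref{eq: hessw} and Lemma~\ref{lem: curvature}, on each compact subset of $\bC^n\times(-\infty,-1]$,
\[
|\nabla^2u_i|+|\partial_tu_i|\leq C\epsilon(R_i)^{-1}\exp\big(-\epsilon(R_i)^{-1/2}/C\big)\rightarrow0.
\]
So, along a subsequence and for $t\leq-1$, the restriction of $u_i$ to the $j$-th sheet converges locally uniformly to an affine function $\ell_j$ on $\Pi_j$ which does not depend on $t$. By \eqref{eq: dom} at $t=-1$ we have $|\ell_j|\leq1$ on the unit ball. Hence $|\ell_j|\leq1+|\bx|$.

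Now apply \eqref{eq: mv} on $L^i$ from time $-2K^2$. The bound \eqref{eq: dom} controls the tails of the integrals, so
\[
\limsup_{i\rightarrow\infty}\ \sup_{Q_K}u_i^2\leq\sup_{\substack{|q|\leq K\\ -K^2\leq\tau\leq0}}\ \sum_{j=1}^N\int_{\Pi_j}(1+|\bx|)^2\rho_{q,\tau}(\cdot,-2K^2)\leq C_1^2K^2.
\]
This proves \eqref{eq: claim}.

Fix $K>1$ with $2C_1\leq K^{1/2}$. For large $R$ and all $R'\geq R$, \eqref{eq: claim} gives
\[
(KR')^{-2}W(KR')\leq K^{-1/2}\epsilon(R')\leq K^{-1/2}\epsilon(R).
\]
Thus $\epsilon(KR)\leq K^{-1/2}\epsilon(R)$, and iterating gives $\epsilon(R)\leq CR^{-1/2}$.
\end{proof}

We can now determine the sheets, and the function $w$ on them, in a region much larger than the parabolic one.

\begin{prop}\label{prop: asymptotics}
There are Lagrangian subspaces $\Pi_1,\ldots,\Pi_N$, points $b_1,\ldots,b_N\in\bC^n$ and a time $t_0<0$ with the following property. For each point of the flow with $t\leq t_0$ and $|\bx|\leq|t|^{5/9}$, there is an index $j$ such that
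\[
{\rm dist}(\bx,b_j+\Pi_j)\leq|t|^{-1},\qquad|w-\omega(b_j,\bx)|\leq C.
\]
\end{prop}
\begin{proof}
We write $O(|t|^{-\infty})$ for a quantity which decays faster than every power of $|t|$. Proposition~\ref{prop: decay} gives $\Lambda(|t|^{1/2})\geq C^{-1}|t|^{1/16}$, and $\frac59<\frac9{16}$. So Lemma~\ref{lem: curvature} and \eqref{eq: hessw} imply
\begin{equation}\label{eq: rapid}
|A|+|\nabla A|+|\partial_tw|=O(|t|^{-\infty})\qquad\text{on }\{|\bx|\leq2|t|^{5/9}\}.
\end{equation}
Take $t_0$ very negative, and suppose that $t\leq t_0$ and $|F(p,t)|\leq|t|^{5/9}$. Since $\partial_tF=H$, the trajectory of $p$ stays in the region of \eqref{eq: rapid} at all earlier times. The tangent plane at $p$ rotates with speed at most $C|\nabla H|$. Hence the position, the tangent plane and the value of $w$ at $(p,t')$ all converge as $t'\rightarrow-\infty$, and each changes by $O(|t|^{-\infty})$ over the interval $(-\infty,t]$.

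By Proposition~\ref{prop: planes} we may assume that, for $t\leq t_0$, the part of $L_t$ in $\{|\bx|\leq|t|^{1/2}\}$ consists of $N$ nearly flat discs. Each has intrinsic diameter at most $3|t|^{1/2}$, meets the boundary sphere transversely, and passes within $\frac14|t|^{1/2}$ of the origin. By transversality the discs can be labeled $S_1(t),\ldots,S_N(t)$ so as to vary continuously.

Choose $p_j\in S_j(t_0)$ with $|F(p_j,t_0)|\leq\frac14|t_0|^{1/2}$. Then $p_j\in S_j(t)$ for all $t\leq t_0$. Let $b_j$ and $\Pi_j$ be the limits of its position and its tangent plane. Integrating \eqref{eq: rapid} along paths in $S_j(t)$ starting from $p_j$ gives
\[
{\rm dist}(\bx,b_j+\Pi_j)+|(\bx-b_j)^{\perp}|=O(|t|^{-\infty})\qquad\text{on }S_j(t).
\]
By \eqref{eq: gradw}, the gradient of $w_{b_j,0}=w-\omega(b_j,\bx)$ is also $O(|t|^{-\infty})$ there. This function is bounded at $(p_j,t)$, so it is bounded on $S_j(t)$ uniformly in $t$.

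Finally, let $(p,t)$ be any point as in the statement. Its backward trajectory is bounded, so there is a $j$ with $p\in S_j(t')$ for all sufficiently negative $t'$. The two estimates follow by letting $t'\rightarrow-\infty$ and using the first paragraph.
\end{proof}

A last application of the mean value inequality carries this information to the tips.

\begin{prop}\label{prop: none}
There are no unsteady flows.
\end{prop}
\begin{proof}
The numbers $a_i=\sup_{t\leq-i}|A|$ are bounded. They are positive, since a flow which is flat at one time stays flat. Choose $Z_i=(p_i,t_i)$ with $t_i\leq-i$ and $|A|(Z_i)\geq a_i/2$, and put $s_i=|A|(Z_i)^{-1}$. The rescaled flows have $|A|\leq2$, with $|A|=1$ at the base point, so a subsequence of $(Z_i,s_i)$ is a tip sequence.

Let $D_i=|q_i|$. Propositions~\ref{prop: tips} and~\ref{prop: decay} give
\[
|t_i|+s_iD_i\leq C\big(D_i+|t_i|^{1/2}\big)^{3/2}.
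\]
Since $|t_i|\rightarrow\infty$, it follows that $D_i\rightarrow\infty$ and
\begin{equation}\label{eq: sizes}
|t_i|\leq CD_i^{3/2},\qquad C^{-1}\leq s_i\leq CD_i^{1/2}.
\end{equation}
We may assume that $q_i/D_i$ converges to a unit vector $e$. Consider the caloric functions
\[
u_i=w+D_i\,\omega(e,\bx).
\]
We claim that $u_i=o(D_i)$ near the tips.

Set $\tau_i=-D_i^{19/10}$. With $\Pi_j,b_j$ as in Proposition~\ref{prop: asymptotics}, choose $\sigma\in(0,1)$ so that ${\rm dist}(e,\Pi_j)>2\sigma$ whenever $e\notin\Pi_j$. Let $B^i$ be the ball of radius $\sigma D_i$ about $D_ie$. As $|\tau_i|^{5/9}=D_i^{19/18}$, for large $i$ Proposition~\ref{prop: asymptotics} applies at every point of $L_{\tau_i}\cap B^i$. The index $j$ which it provides must satisfy $e\in\Pi_j$. At such a point
\[
\begin{aligned}
u_i&=\omega(b_j,\bx)+D_i\,\omega(e,\bx)+O(1)\\
&=\omega(b_j,\bx-D_ie)+D_i\,\omega(e,\bx-b_j)+O(1),
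\end{aligned}
\]
by the antisymmetry of $\omega$. Since $\Pi_j$ is Lagrangian and contains $e$, we have $|\omega(e,\bx-b_j)|\leq|\tau_i|^{-1}$. Therefore
\[
|u_i|\leq C(1+|\bx-D_ie|)\qquad\text{on }L_{\tau_i}\cap B^i.
\]
On the rest of $L_{\tau_i}$ we use the crude bound $|u_i|\leq C(D_i^2+|\bx|^2)$.

Let $Z=(p,t)$ be a point near the tips. By \eqref{eq: sizes} we have $|F(Z)-D_ie|=o(D_i)$ and $\frac12|\tau_i|\leq t-\tau_i\leq|\tau_i|$. Applying \eqref{eq: mv} from time $\tau_i$, and integrating separately over $B^i$ and its complement, we get
\[
u_i(Z)^2\leq C\big(1+|F(Z)-D_ie|^2+|\tau_i|\big)+CD_i^4\exp\big(-D_i^{1/10}/C\big)=o(D_i^2).
\]
This proves the claim.

Combining the claim with Lemma~\ref{lem: criterion}$(i)$ and \eqref{eq: sizes}, we find that near the tips
\[
2t_i\theta+\omega(q_i+D_ie,\bx)+k_i=o(D_i)+O(s_i^2)=o(s_iD_i).
\]
On the other hand $|q_i+D_ie|\geq D_i$ for large $i$. By Lemma~\ref{lem: criterion}$(ii)$ the non-flat limit flow satisfies \eqref{eq: relation}, contradicting Definition~\ref{defn: unsteady}.
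\end{proof}

The results of the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm: main2}]
We first show, by induction on $n$, that some non-flat limit flow satisfies $H=v^{\perp}$ for a constant vector $v$. Apply Lemma~\ref{lem: pick} at a fixed point where $A\neq0$, with $r_i\rightarrow\infty$. This gives a non-flat admissible limit flow. By Proposition~\ref{prop: none}, that flow has in turn a non-flat limit flow $L'$ with $cH=v^{\perp}$ for some $(c,v)\neq0$. If $c\neq0$ we are done.

If $c=0$, then $v\neq0$ is everywhere tangent to $L'$. By completeness, after a rigid motion,
\[
L'_t=L''_t\times\bR\subset\bC^{n-1}\times\bC.
\]
Since $L'$ is not flat we have $n\geq2$, and $L''$ is a non-flat admissible flow in $\bC^{n-1}$. By induction $L''$ has a non-flat limit flow of the required kind. Its product with $\bR$ is a limit flow of $L'$, and hence of the original flow. This completes the induction.

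Now suppose that $(i)$ fails. Then the soliton just found has $H=v^{\perp}\not\equiv0$. Its limit flows are limit flows of the original flow, so Proposition~\ref{prop: planes} applies to it. Along a blow-down sequence of the soliton we have $v^{\perp}=R_i^{-1}H\rightarrow0$, so every limiting plane contains $v$. Thus $(ii)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main1}]
Choose points $Y_i$ converging to $(x_0,T)$ with $|A|(Y_i)\rightarrow\infty$, and apply Lemma~\ref{lem: pick} with $r_i=|A|(Y_i)^{-1/2}$. We obtain a non-flat admissible limit flow, whose centers converge to $(x_0,T)$ and whose scales tend to zero. By Theorem~\ref{thm: main2}, a sequence of rescalings of this limit converges to a non-flat special Lagrangian or translator. Each member of that sequence is itself a limit of rescalings of $L_t$, with centers converging to $(x_0,T)$ and scales tending to zero. A diagonal sequence has the required properties.
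\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
If the statement fails for some $\delta$, then for each $i$ there is a point $Y_i$, with $a_i=|A|(Y_i)\geq i$, at which it fails with $K=i$. Lemma~\ref{lem: pick}, with $r_i=\sqrt i/a_i$, gives a tip sequence with $Z_i\in U(Y_i,r_i)$ and $s_i\leq1/a_i$.

By Theorem~\ref{thm: main2}, the limit of this sequence has a non-flat special Lagrangian or translator as a limit flow. After changing the base point and the scale, we may assume that this soliton has $|A|=1$ at its base point. So the limit of the tip sequence is $\frac{\delta}{2}$-close to the soliton at some fixed point and some fixed scale. For large $i$, the original flow is then $\delta$-close to the soliton at a scale at most $Cs_i$, and at a point within parabolic distance $r_i+Cs_i$ of $Y_i$. Both quantities are less than $i/a_i$ for large $i$, which is a contradiction.
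\end{proof}

\end{document}
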